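\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),leftmargin=22pt}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\renewcommand{\P}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\ind}{\mathbf 1}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\fH}{\mathfrak H}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fW}{\mathfrak W}
\newcommand{\M}{\mathsf M}
\newcommand{\Rf}{\mathsf R}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\eqd}{\stackrel{d}{=}}
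\newcommand{\IG}{\operatorname{Gamma}^{-1}}

\title{The phase diagram of the half-space KPZ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the 1:2:3 scaling limit of the half-space KPZ line ensemble of Das and Serio for every boundary parameter $\alpha$ and around every location $-\beta t$. Both parameters may depend on $t$, subject to a subexponential bound, and the answer is governed by $\nu=\lim(\alpha+\beta)t^{1/3}$.

For $\nu>-\infty$, the limit at the boundary is a half-space Airy line ensemble. In the bulk it is the Airy line ensemble, with one wanderer if $\nu$ is finite. For $\nu=-\infty$, which includes the bound phase, the top curve detaches and converges to a Brownian motion. The other curves converge to an independent pinned half-space Airy line ensemble at the boundary, and to an independent Airy line ensemble in the bulk. The convergence to these line ensembles holds in total variation on compact sets that avoid the boundary. We also show that deleting the top curve at parameter $\alpha<0$ gives the ensemble at parameter $-\alpha$ near the boundary, up to an error that vanishes in total variation.
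\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix $\alpha\in\R$ and let $\cZ_\alpha$ solve the stochastic heat equation on the negative half-line,
\[
\partial_t\cZ_\alpha=\tfrac12\partial_{xx}\cZ_\alpha+\cZ_\alpha\,\xi,\qquad
\partial_x\cZ_\alpha(0,t)=-(\alpha-\tfrac12)\cZ_\alpha(0,t),\qquad \cZ_\alpha(\cdot,0)=\delta_0,
\]
where $\xi$ is space-time white noise. Then $\log\cZ_\alpha$ is the narrow wedge solution of the half-space KPZ (HSKPZ) equation. It is the free energy of a continuum polymer that starts on a wall. The wall binds the polymer when $\alpha<0$ (subcritical) and does not when $\alpha>0$ (supercritical). The crossover occurs for $\alpha$ of order $t^{-1/3}$ (critical).

Das and Serio \cite[Theorem 1.2]{DS} embedded $\log\cZ_\alpha(\cdot,t)$ as the top curve of the \emph{HSKPZ line ensemble} $(\cH_i^\alpha(\cdot,t))_{i\in\N}$. It has the following Gibbs property. Given everything else, the first $k$ curves on $[A,0]$ are independent Brownian motions with drifts $(-1)^i\alpha$, reweighted by $\exp(-\sum_{i\le k}\int_A^0e^{\cH^\alpha_{i+1}-\cH^\alpha_i})$. For $\beta\ge0$ they studied the scaled ensemble
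\begin{equation}\label{scale}
\fH_i^{t,\alpha;\beta}(x)=\frac{\cH_i^\alpha(xt^{2/3}-\beta t,t)+t/24+\beta^2t/2-\beta xt^{2/3}}{t^{1/3}},\qquad x\le\beta t^{1/3}.
\end{equation}
They proved that it is tight when $\beta=0$ and either $\alpha>0$ is fixed or $\alpha=\mu t^{-1/3}$. They also proved that it converges to the Airy line ensemble for fixed $\alpha$ and fixed $\beta>\max\{-\alpha,0\}$. Three problems were left open: the limit at the wall; the range $\alpha+\beta<0$, where they expected a Gaussian top curve; and the window $\alpha+\beta=\mu t^{-1/3}$, where they predicted Airy wanderers.

We solve all three. With $\nu=\lim(\alpha+\beta)t^{1/3}$, the phase diagram is as follows.
\begin{center}
\begin{tabular}{llll}
\toprule
 & $\nu=+\infty$ & $\nu\in\R$ & $\nu=-\infty$\\
\midrule
wall, $\beta=0$ & pinned Airy & half-space Airy & Brownian curve above pinned Airy\\
bulk, $\beta t^{1/3}\to\infty$ & Airy & Airy with a wanderer & Brownian curve above Airy\\
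\bottomrule
\end{tabular}
\end{center}

\subsection{Main results}

\subsubsection{Scaling limit results}
Let $\mathcal A$ be the stationary Airy line ensemble \cite{CH}. Let $\mathcal A^{\mathrm{hs};\varpi}$ be the half-space Airy line ensemble of \cite{DY} for $\varpi\in\R$, and the pinned ensemble of \cite{DSY} for $\varpi=\infty$. For $\nu\in(-\infty,\infty]$ put
\[
\fA_i(x)=2^{-1/3}\mathcal A_i(2^{-1/3}x)-\frac{x^2}2,\qquad
\fL^\nu_i(x)=2^{-1/3}\mathcal A_i^{\mathrm{hs};2^{-1/3}\nu}(-2^{-1/3}x)-\frac{x^2}2\quad(x\le0).
\]
These ensembles have the Brownian Gibbs property, on $\R$ and on $(-\infty,0)$ respectively. We will often use the theorem of Dimitrov and Matetski \cite{DM}: \emph{the law of an $\N$-indexed Brownian Gibbs line ensemble on an interval is determined by the finite-dimensional distributions of its top curve.}

For a random function $f$ and an independent two-sided Brownian motion $B$, set
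\[
\Rf_\nu f(x)=\sup_{y\le x}\{f(y)+B(x)-B(y)-\nu(x-y)\},\qquad \Rf_\infty f=f.
\]
Let $\fW^\nu$ be the Brownian Gibbs line ensemble on $\R$ whose top curve has the law of $\Rf_\nu\fA_1$. Thus $\fW^\infty=\fA$. For finite $\nu$ its existence is part of the theorem, and it is the Airy line ensemble with one wanderer (Remark \ref{r:wand}).

Throughout, $t\to\infty$ along a sequence, and $\alpha=\alpha_t\in\R$ and $\beta=\beta_t\ge0$ satisfy
\begin{equation}\label{hyp}
\log(1+|\alpha|+\beta)=o(t^{1/3}),\qquad(\alpha+\beta)t^{1/3}\to\nu\in[-\infty,\infty].
\end{equation}
We assume either $\beta=0$ (\emph{at the wall}, $\Lambda=(-\infty,0]$) or $\beta t^{1/3}\to\infty$ (\emph{in the bulk}, $\Lambda=\R$). Line ensembles converge in $\cC(\N\times\Lambda)$, with the topology of uniform convergence on compact sets.

\begin{theorem}[Phase diagram]\label{main}
Assume \eqref{hyp}.
\begin{enumerate}
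\item At the wall, if $\nu>-\infty$, then $\fH^{t,\alpha;0}\Rightarrow\fL^\nu$.
\item In the bulk, if $\nu>-\infty$, then $\fH^{t,\alpha;\beta}\Rightarrow\fW^\nu$.
\item If $\nu=-\infty$, then $(\fH^{t,\alpha;\beta}_{i+1})_{i\in\N}$ converges weakly to $\fL^\infty$ at the wall and to $\fA$ in the bulk. Put
\[
\Gamma_t(s)=\cH_1^\alpha(\alpha t+s,t)+\frac t{24}+\frac{\alpha^2t}2+\alpha s,\quad 0\le s\le|\alpha|t,\qquad\tau=|\alpha+\beta|\,t.
\]
Jointly with the lower curves, $(\tau^{-1/2}\Gamma_t(u\tau))_{u\in[0,1]}$ converges to a standard Brownian motion that is independent of their limit. Moreover, $\Gamma_t$ can be coupled to a standard Brownian motion $B$ so that $t^{-1/3}\sup_{0\le s\le|\alpha|t}|\Gamma_t(s)-B(s)|$ is tight.
\end{enumerate}
\end{theorem}

In part (c), $s=\tau$ corresponds to the location $-\beta t$. When $\beta t^{1/3}$ stays bounded, \eqref{scale} is a translate of $\fH^{t,\alpha;0}$ plus an affine function. So Theorem \ref{main} describes all limit points for all parameters that obey the growth bound in \eqref{hyp}. Some such bound is needed: by \eqref{up} below, $\alpha=\exp(ct^{1/3})$ lowers the top curve by about $ct^{1/3}$.

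\begin{remark}\label{r:wand}
The Airy line ensemble with one wanderer \cite{AFM,Dim} is the limit of geometric last passage percolation (LPP) in which one row has a critically tuned parameter. By the symmetry of Schur functions that row can be placed last. The last passage recursion across it has the scaling limit $\Rf_\nu\fA_1$, as in the proof of Proposition \ref{zero}(c). This is why we call $\fW^\nu$ a wanderer ensemble. The proofs use only its definition above.
\end{remark}

\subsubsection{Total variation results}
Let $G$ be the ensemble that converges in Theorem \ref{main}. That is, $G=\fH^{t,\alpha;\beta}$, with the top curve deleted if $\nu=-\infty$.

\begin{theorem}\label{tv}
Assume \eqref{hyp} and fix $k\in\N$.
\begin{enumerate}
\item For every compact interval $J$ in the interior of $\Lambda$, the law of $(G_1,\dots,G_k)|_J$ converges in total variation.
\item Suppose $\beta=0$ and $\alpha t^{1/3}\to-\infty$. For every $M>0$, the total variation distance between the laws of
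\[
(\cH^\alpha_2,\dots,\cH^\alpha_{k+1})(\cdot,t)\quad\text{and}\quad(\cH_1^{-\alpha},\dots,\cH_k^{-\alpha})(\cdot,t),
\]
restricted to $[-Mt^{2/3},0]$, tends to zero.
\end{enumerate}
\end{theorem}

Part (b) includes the layer of width $O(1)$ at the wall, which the scaling limit does not see.

\subsubsection{Fixed time results}
The proofs rest on three exact identities. Write $\cZ(x,0;y,s)$ for the propagator of the stochastic heat equation on $\R$.

\begin{proposition}\label{iden}
Fix $t\ge1$ and $\alpha\in\R$. The following hold for processes indexed by $x\le0$.
\begin{enumerate}
\item The law of the following process does not depend on $\alpha$:
\begin{equation}\label{down}
\cZ_\infty(x,t):=e^{\cH_1^\alpha(x,t)}\int_x^0e^{\cH_2^\alpha(y,t)-\cH_1^\alpha(y,t)}\,dy.
\end{equation}
\item If $B$ is a Brownian motion independent of $\cZ_\infty$, then
\begin{equation}\label{up}
\cZ_\alpha(x,t)\eqd\int_{-\infty}^x\cZ_\infty(y,t)\,e^{B(x)-B(y)-\alpha(x-y)}\,dy.
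\end{equation}
\item For $\alpha=0$, we have $\cZ_0(x,t)\eqd2\int_\R\cZ(0,0;y,t/2)\,\cZ(x,0;y,t/2)\,dy$.
\end{enumerate}
\end{proposition}

\subsection{Proof ideas}
The process $\cZ_\infty$ is the partition function of a polymer that may not return to the wall. By Proposition \ref{iden}(a), we may study it at whichever $\alpha$ is convenient. At the wall we take $\alpha=0$, where part (c) reduces the problem to the full space. In the bulk we take $\alpha=1$. Then \eqref{up} gives the top curve for every $\alpha$. When the top curve detaches, it is so steep that the integral in \eqref{down} localizes at $y=x$. Hence the second curve is close to $\log\cZ_\infty$.

It remains to pass from the first two curves to all curves, uniformly in the parameters. We show that the sum of the first $k$ curves is a concave function plus a remainder no rougher than Brownian motion. Tightness then follows from pointwise bounds, which come from a Cameron--Martin shift. No estimate on the normalizing constants of the Gibbs measures is needed.

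\subsection{Related works}

\subsubsection*{Zero temperature}
The half-space transition goes back to Baik and Rains \cite{BR}. For geometric LPP, Pfaffian formulas have led to line ensemble limits at criticality \cite{DY}, away from the boundary \cite{Zho,DZ}, and in the pinned regimes \cite{DDY}. Curve separation is proved there in \cite{DZ,DDY}, and Theorem \ref{main} is a positive temperature counterpart of these works. The half-space directed landscape was constructed in \cite{DaZ}. Syed \cite{Sye} expressed the critical half-space Airy line ensemble through the Airy sheet, and announced an extension to the HSKPZ equation at $\alpha=0$. We use his zero temperature results.

\subsubsection*{Positive temperature}
The one-point transition at $x=0$ is due to Imamura, Mucciconi and Sasamoto \cite{IMS}. For the half-space log-gamma (HSLG) polymer, see \cite{BW} for the point-to-line transition, \cite{BCD} for the line ensemble, and \cite{DZhu} for the bound phase. Das, He and Tao \cite{DHT} treat the HSKPZ sheet when both ends of the polymer are in the bulk. The case of Theorem \ref{main}(b) with fixed $\alpha,\beta$ and $\nu=\infty$ is \cite[Theorem 1.7]{DS}.

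Our tools have the following origins. Identity \eqref{up} is a process-level form of a symmetry found in \cite{BR,BBC,Par}. Identity \eqref{down} combines the reflection principle with the Wronskian structure of \cite{OW}. Proposition \ref{iden}(c) is the continuum form of an observation of Bisi, O'Connell and Zygouras \cite{BOZ}. Log-concavity was used to bound the increments of line ensembles by Wu \cite{Wu2}.

\subsection*{Organization}
Section \ref{s2} proves Proposition \ref{iden} and its zero temperature analogue. Section \ref{s3} contains the Gibbs estimates. Section \ref{s4} finds the limits of the first two curves, and Section \ref{s5} proves the two theorems.

\subsection*{Notation}
We set $\ka=t^{1/3}$, $a=\alpha\ka$, $b=\beta\ka$ and $F=\fH^{t,\alpha;\beta}$, so that $a+b\to\nu$. The interior of $\Lambda$ is $\Lambda^\circ$. A term $o_\P(1)$ tends to zero in probability.

\section{Three identities for the half-space KPZ equation}\label{s2}

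\subsection{The HSLG polymer}
Let $(W_{i,j})_{1\le j\le i}$ be independent, with $W_{i,j}\sim\IG(2\theta)$ for $j<i$ and $W_{i,i}\sim\IG(\alpha+\theta)$. Define a symmetric array by $w_{i,j}=w_{j,i}=W_{i,j}$ for $j<i$, and $w_{i,i}=W_{i,i}/2$. Let $Z^{(r)}(p,q)$ be the $w$-partition function of $r$ disjoint up-right paths from $(1,r),\dots,(1,1)$ to $(p,q),\dots,(p,q-r+1)$. Put $Z^{(0)}=1$ and $L_r=\log(2Z^{(r)}/Z^{(r-1)})$.

Then $Z_\alpha:=e^{L_1}$ is the $W$-partition function of paths from $(1,1)$ that stay in $\{j\le i\}$ \cite[Section 2]{DS}. Let $Z_\infty(p,q)$ be the partition function of paths from $(2,1)$ to $(p,q)$ that stay in $\{j<i\}$. It does not involve $\alpha$.

Take $\theta=\frac12+\sqrt N$ and $n=\lfloor Nt/2\rfloor+1$, and let $N\to\infty$ with $t$ fixed. The site $(p,q)$ has position $(q-p)/\sqrt N$ and time $(p+q)/N$. A hat denotes multiplication by $N^{(p+q)/2}$. Off the diagonal, $\omega_{i,j}=2\sqrt N\,W_{i,j}$ has mean one and variance $O(N^{-1/2})$. We use two convergence results.
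\begin{enumerate}[label=(I\arabic*),leftmargin=28pt]
\item Along the staircase $(n,n),(n+1,n),(n+1,n-1),\dots$, the curves $L_i+\frac{p+q}2\log N$ converge jointly and locally uniformly to $\cH_i^\alpha(\cdot,t)$ \cite[Theorem 2.3]{DS}.\footnote{The centering displayed in \cite[Definition 2.2]{DS} has an additional term $\frac{i-1}2\log N$, which we read as a misprint. The unscaled curves interact through the terms $e^{L_{i+1}(s^+)-L_i(s^-)}$ of Lemma \ref{det}. The centering used here is the one that produces the prefactor $N^{-1/2}$ in \cite[Definition 4.2]{DS}, on which the proof of that theorem rests.}
\item $\hat Z_\alpha$ converges to $\cZ_\alpha$ locally uniformly in position and time. The normalized full-space partition functions converge to $\cZ$ locally uniformly in both endpoints. See \cite{AKQ,BC}, and \cite[Theorem 2.1]{DHT} for this formulation.
\end{enumerate}

\subsection{Proof of Proposition \ref{iden}(a)}

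\begin{lemma}\label{det}
Let $w$ be any symmetric array of positive weights. Let $s_0,\dots,s_k$ be a down-right path in $\{q\ge2\}$, with $s_0$ on the diagonal. Write $s_l^+$ for the endpoint of its $l$th edge with the larger coordinate sum, and $s_l^-$ for the other endpoint. Then
\[
Z_\infty(s_k)=e^{L_1(s_k)}\sum_{l=1}^ke^{L_2(s_l^+)-L_1(s_l^-)}.
\]
\end{lemma}

\begin{proof}
Let $u=Z^{(1)}$, and let $v(p,q)$ be the same sum over paths started from $(1,2)$. By symmetry, $v(q,p)$ is the sum over paths from $(2,1)$ to $(p,q)$. So $u(p,q)=w_{1,1}(v(p,q)+v(q,p))$. Reflecting a path up to its first visit to the diagonal gives $Z_\infty(p,q)=v(q,p)-v(p,q)$ for $q\le p$. Hence $\rho:=Z_\infty/u$ equals $1/w_{1,1}-2v/u$, and it vanishes on the diagonal.

The Lindstr\"om--Gessel--Viennot formula gives the first equality in
\[
Z^{(2)}(p,q)=v(p,q)u(p,q-1)-v(p,q-1)u(p,q)=v(p-1,q)u(p,q)-v(p,q)u(p-1,q).
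\]
The second holds because both $u$ and $v$ satisfy $f(p,q)=w_{p,q}(f(p-1,q)+f(p,q-1))$. Thus along the $l$th edge $\rho$ increases by
\[
\frac{2Z^{(2)}(s_l^+)}{u(s_l^+)u(s_l^-)}=2e^{L_2(s_l^+)-L_1(s_l^-)}.
\]
Sum over $l$ and multiply by $u(s_k)=\frac12e^{L_1(s_k)}$.
\end{proof}

Apply the lemma to the staircase in (I1). After centering, each term of the sum carries a factor $N^{-1/2}$, so we have a Riemann sum. Therefore $\hat Z_\infty$ converges locally uniformly along the staircase to the right side of \eqref{down}. Since $Z_\infty$ does not involve $\alpha$, part (a) follows.\qed

\subsection{Proof of Proposition \ref{iden}(b)}

\textbf{Step 1.} We first prove a discrete identity. Consider an array of size $m+1$ with $W_{i,j}\sim\IG(\theta_i+\theta_j)$ and $W_{i,i}\sim\IG(\theta_i+\alpha)$. Define $z_{k,i}$ by $z_{k,1}\cdots z_{k,r}=Z^{(r)}(m+1,k)$, and put $\pi_k=\prod_{i\le k}z_{k,i}$. By the geometric RSK correspondence for symmetric arrays \cite[Section 5]{OSZ}, the density of $(\log z_{k,i})_{1\le i\le k\le m+1}$ is proportional to
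\begin{equation}\label{osz}
\prod_{i=1}^{m+1}z_{m+1,i}^{(-1)^i\alpha}\prod_{k=1}^{m+1}\Big(\frac{\pi_k}{\pi_{k-1}}\Big)^{-\theta_k}
\exp\bigg(-\frac1{2z_{m+1,m+1}}-\sum_{1\le i\le k\le m}\Big(\frac{z_{k,i}}{z_{k+1,i}}+\frac{z_{k+1,i+1}}{z_{k,i}}\Big)\bigg).
\end{equation}
Take $\theta_1=\dots=\theta_m=\theta$ and $\theta_{m+1}=\gamma>|\alpha|$. Write $\lambda_i=z_{m,i}$ and $\lambda_{m+1}=\frac12$. The integral over the row $k=m+1$ factorizes into a gamma integral and $m$ integrals of the form
\[
\int_0^\infty y^{s-1}e^{-\lambda_i/y-y/\lambda_{i-1}}dy=2(\lambda_{i-1}\lambda_i)^{s/2}K_s\big(2\sqrt{\lambda_i/\lambda_{i-1}}\big),
\]
where $K_s$ is the Bessel function. After this integration, the factors that involve $\alpha$ or $\gamma$ equal a constant times
\[
\lambda_1^{-(\alpha+\gamma)/2}\prod_{i=2}^{m+1}K_{(-1)^i\alpha-\gamma}\big(2\sqrt{\lambda_i/\lambda_{i-1}}\big).
\]
Since $K_s=K_{-s}$, the law of $(Z^{(1)}(m+1,k))_{k\le m}$ is symmetric in $\alpha$ and $\gamma$.

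Multiply both versions of this vector by $2\gamma$ and let $\gamma\to\infty$. If $\gamma$ is the column parameter, only paths with one site in column $m+1$ survive. If $\gamma$ is the boundary parameter, only paths that avoid the diagonal after $(1,1)$ survive. We obtain
\begin{equation}\label{dup}
\big(Z_\alpha(m,k)\big)_{k\le m}\eqd\Big(\sum_{j\le k}Z_\infty(m,j)\,\eta_j\cdots\eta_k\Big)_{k\le m},
\end{equation}
where the $\eta_j\sim\IG(\alpha+\theta)$ are independent of each other and of $Z_\infty$.

\textbf{Step 2.} Take $m=n+\lfloor N^{2/3}\rfloor$. We transfer the convergence of $\hat Z_\infty$ from the line $p+q=2n$ to the column $p=m$. The ballot formula and Stirling's formula give
\begin{equation}\label{mean}
\E\hat Z_\infty(p,q)\le Ce^{-(p-q)^2/(CN)}
\end{equation}
on that line and on that column. By Skorokhod's theorem, assume that the convergence on the line is almost sure. The weights beyond the line are independent of it.

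Let $(m,j)$ have position $y$ in a compact subset of $(-\infty,0)$. Run a simple random walk backwards from $(m,j)$ to the line, killing it on the diagonal. It takes $O(N^{2/3})$ steps. Then $\hat Z_\infty(m,j)$ is the average, over this walk, of $\prod\omega$ times the value of $\hat Z_\infty$ at the endpoint.

By \eqref{mean}, walks that move farther than $N^{2/5}$ contribute $O(\exp(-cN^{2/15}))$ in expectation. The other walks avoid the diagonal and end at position $y+o(1)$. Their total weight has mean $1-o(1)$. Its second moment is at most $\E(1+CN^{-1/2})^I=1+o(1)$, where $I$ counts the meetings of two independent walks; here we use that $I/N^{1/3}$ has uniformly bounded exponential moments. So, conditionally on the line, their contribution converges to $\cZ_\infty(y,t)$ in $L^1$, uniformly for $y$ in the compact set.

\textbf{Step 3.} Multiply \eqref{dup} by $N^{(m+k)/2}$, where $(m,k)$ has position tending to $x<0$. By (I2) the left side converges to $\cZ_\alpha(x,t)$. The right side is
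\[
N^{-1/2}\sum_{j\le k}\hat Z_\infty(m,j)\prod_{l=j}^k\sqrt N\eta_l.
\]
The variables $\log(\sqrt N\eta_l)$ have mean $-\alpha N^{-1/2}+O(N^{-1})$ and variance $N^{-1/2}+O(N^{-1})$. So their partial sums converge to a Brownian motion with drift $-\alpha$. By Step 2, the terms with position in $[-M,x]$ converge to the integral over $[-M,x]$ in \eqref{up}. Since $\E\sqrt N\eta_l\le1+CN^{-1/2}$, the bound \eqref{mean} shows that the other terms have expectation tending to zero as $M\to\infty$, uniformly in $N$. The argument applies jointly to finitely many $x<0$, and both sides of \eqref{up} are continuous up to $x=0$.\qed

\subsection{Proof of Proposition \ref{iden}(c)}
Let $Z^*(m,k)$ be the $w$-partition function of paths from $(m,1)$ to $(1,k)$ with steps $(-1,0)$ and $(0,1)$. We use the following facts from \cite[Sections 3--6]{BOZ}. The geometric Burge correspondence maps symmetric $m\times m$ arrays bijectively to triangular arrays $z^*$, and $z^*_{k,1}=Z^*(m,k)$. Like geometric RSK, it preserves volume in logarithmic coordinates. The quantities $\prod_{i,j}w_{i,j}$ and $\sum_{i,j}1/w_{i,j}$ are given by the same functions of the output for the two maps.

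When $\alpha=0$, the density of $\log w$ is proportional to $(\prod_{i,j}w_{i,j})^{-\theta}\exp(-\frac12\sum_{i,j}1/w_{i,j})$. Hence the two outputs have the same law, and $(Z_0(m,k))_{k\le m}\eqd(2Z^*(m,k))_{k\le m}$.

A path counted by $Z^*$ meets the diagonal exactly once. Reflecting its second part gives
\[
2N^{(m+k)/2}Z^*(m,k)=\sqrt N\sum_j\big(\sqrt N\,W_{j,j}\big)P_m(j)P_k(j).
\]
Here $P_k(j)$ is the average of $\prod\omega$ over a simple random walk of $k-1$ steps from $(k,1)$, on the event that it ends at $(j,j)$; the last site is omitted from the product.

Take $m=n$, let $(k-m)/\sqrt N\to x$, and put $y_j=(2j-m-1)/\sqrt N$. We have $\max_{j\le m}|\sqrt NW_{j,j}-1|=o_\P(1)$. By (I2), $\frac12\sqrt NP_k(j)$ converges to $\cZ(x,0;y_j,t/2)$ locally uniformly. So the terms with $|y_j|\le M$ converge to the claimed integral, restricted to $[-M,M]$.

By Cauchy--Schwarz, the other terms are negligible as $M\to\infty$ once we show
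\[
\sqrt N\,\E\sum_je^{\pm2y_j}P_k(j)^2\le C.
\]
Absorb the exponential into a tilt of the two walks, at the cost of a bounded factor. The sum becomes $\E[(1+\operatorname{Var}\omega)^I;\text{ the walks end together}]$, with $I$ the number of their meetings. The walks meet at time $l$ with probability at most $C(1+l)^{-1/2}$. Expanding over the meeting times therefore gives the bound $CN^{-1/2}\sum_{r\ge0}C^r/\Gamma(\frac{r+1}2)$, as required.\qed

\subsection{The identities at zero temperature}
We recall three facts from \cite[Section 1.2]{DSY}. First, $\fL^\nu\Rightarrow\fL^\infty$ as $\nu\to\infty$. Second, $\fL_1^\infty(x)+x^2/2$ converges in law as $x\to-\infty$. Third, almost surely
\begin{equation}\label{pin}
\fL_1^\infty(0)=\fL_2^\infty(0)>\fL_3^\infty(0)=\fL_4^\infty(0)>\cdots.
\end{equation}
Let $\mathcal L$ be the directed landscape \cite{DOV}, and put $\mathfrak S(x,y)=2^{-1/3}\mathcal L(2^{-1/3}x,0;2^{-1/3}y,\frac12)$.

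\begin{proposition}\label{zero}
For $\nu\in\R$, the following hold for processes indexed by $x<0$.
\begin{enumerate}
\item $\fL_1^0(x)\eqd\sup_{y\in\R}\{\mathfrak S(0,y)+\mathfrak S(x,y)\}$.
\item $\fL_1^\nu(x)+\max_{[x,0]}(\fL_2^\nu-\fL_1^\nu)\eqd\fL_1^\infty(x)$. In particular, $\fL_1^\nu(x)+x^2/2$ is tight from above as $x\to-\infty$.
\item $\fL_1^\nu\eqd\Rf_\nu\fL_1^\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) is \cite[Theorem 1.5(ii)]{Sye} for the top curve.

For the other parts, let $w$ be symmetric with independent geometric entries, of ratio $1/4$ off the diagonal and $c/2$ on it. Let $\lambda_1+\dots+\lambda_r$ and $\lambda_\infty$ be the max-plus versions of $Z^{(r)}$ and $Z_\infty$. Put $s=(18m^2)^{1/3}$ and $c=1-\nu(2s)^{-1/2}$. By \cite{DY}, in the form given in \cite[Appendix B]{Sye}, as $m\to\infty$,
\begin{equation}\label{geo}
(2s)^{-1/2}\big(\lambda_i(m,m+xs)-2m-xs\big)\Rightarrow\fL_i^\nu(x)\quad\text{in }\cC(\N\times(-\infty,0]).
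\end{equation}
Apply Lemma \ref{det} to the weights $e^{w/\e}$ and let $\e\downarrow0$. This gives
\[
\lambda_\infty(m,k)=\lambda_1(m,k)+\max_{k<j\le m}\{\lambda_2(m,j)-\lambda_1(m,j-1)\}.
\]
So under the scaling \eqref{geo}, $\lambda_\infty$ converges locally uniformly on $(-\infty,0)$ to the left side of (b). Since $\lambda_\infty$ does not involve $c$, the law of that process does not depend on $\nu$. Letting $\nu\to\infty$ and using \eqref{pin} identifies it as $\fL_1^\infty$. The last claim in (b) follows by bounding the maximum below by its value at $0$.

For (c), consider an array of size $m$ with ratios $q_iq_j$ off the diagonal and $cq_i$ on it. By RSK \cite{BR}, the interlacing partitions $\lambda^k=\lambda(m,k)$ have weight
\[
c^{\lambda_1^m-\lambda_2^m+\lambda_3^m-\cdots}\prod_{k\le m}q_k^{|\lambda^k|-|\lambda^{k-1}|}.
\]
Now take size $m+1$, zero diagonal, $q_{m+1}=c$, and $q_k=\frac12$ for $k\le m$. The top partition is forced to be $(\lambda_1^m,\lambda_1^m,\lambda_3^m,\lambda_3^m,\dots)$, so $|\lambda^{m+1}|-|\lambda^m|=\lambda_1^m-\lambda_2^m+\cdots$. Hence $(\lambda^k)_{k\le m}$ has the same law as in our original model. A zero diagonal can be avoided at no cost, so
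\[
(\lambda_1(m,k))_{k<m}\eqd\Big(\max_{j\le k}\{\lambda_\infty(m,j)+\eta_j+\dots+\eta_k\}\Big)_{k<m},
\]
with independent geometric variables $\eta_j$ of ratio $c/2$.

Under the scaling \eqref{geo}, the partial sums of the $\eta_j$ converge to $B(x)-\nu x$. The maximum over positions in $[-M,x]$ converges to the corresponding part of $\Rf_\nu\fL_1^\infty(x)$. The maximum over the other positions equals the value of the right side at $-M$, plus an increment of the walk. That value converges in law to $\fL_1^\nu(-M)$. By (b), this second maximum tends to $-\infty$ in probability as $m\to\infty$ and then $M\to\infty$.
\end{proof}

\section{Gibbs estimates and tightness}\label{s3}

For $A<b$, let $\cG_{k,A}$ be generated by $F$ outside $\{1,\dots,k\}\times(A,b]$. By \cite[Lemma 5.3]{DS} and scaling, given $\cG_{k,A}$ the curves $F_1,\dots,F_k$ on $[A,b]$ are independent Brownian motions with drifts $(-1)^ia-b$, reweighted by
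\[
\mathcal W(F)=\exp\Big(-\sum_{i=1}^k\ka^2\int_A^be^{\ka(F_{i+1}-F_i)}\Big).
\]
The same lemma gives the corresponding statements for any consecutive curves, and for bridges on subintervals.

Put $S_k=F_1+\dots+F_k$. The sum of the first $k$ drifts is $\mathsf d_k=-a\ind_{k\text{ odd}}-kb$. Let $h$ be piecewise affine with $h(A)=0$, and let $F^u$ be obtained by adding $uh$ to each of the first $k$ curves. Set $\Delta=\int h'\,(dS_k-\mathsf d_k\,dx)$ and $\sigma=\int(h')^2$. The Cameron--Martin theorem gives, for $\Psi\ge0$,
\begin{equation}\label{cm}
\E[\Psi(F)\mid\cG_{k,A}]=\E\Big[\Psi(F^u)\exp\Big(\ka^2\!\int(1-e^{-\ka uh})e^{\ka(F_{k+1}-F_k)}-u\Delta-\tfrac12ku^2\sigma\Big)\,\Big|\,\cG_{k,A}\Big].
\end{equation}

\subsection{Concavity and contact estimates}

\begin{lemma}\label{dec}
On $[A,b]$, write $S_k=c+\zeta$ with $c=\E[S_k\mid\cG_{k,A}]$. Then $\zeta(A)=0$ and $\E|\zeta(x)-\zeta(y)|^4\le3k^2|x-y|^2$. The function $c$ is concave, and
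\begin{equation}\label{slope}
c'(x)=\mathsf d_k+\E\Big[\ka^3\int_x^be^{\ka(F_{k+1}-F_k)}\,\Big|\,\cG_{k,A}\Big].
\end{equation}
\end{lemma}

\begin{proof}
The weight $\mathcal W$ is log-concave. By \cite[Theorem 5.1]{BL}, reweighting a Gaussian measure by a log-concave function does not increase the centered fourth moment of a linear functional. Apply this with the integrals in $\mathcal W$ replaced by Riemann sums, and pass to the limit by dominated convergence. This gives the moment bound.

Next take $\Psi=1$ and $h(y)=\min\{y,x\}-A$ in \eqref{cm}, and differentiate at $u=0$. This is allowed because $\mathcal W\le1$ and the supremum of Brownian motion has all exponential moments. We get
\[
c(x)-c(A)-\mathsf d_k(x-A)=\E\Big[\ka^3\int he^{\ka(F_{k+1}-F_k)}\,\Big|\,\cG_{k,A}\Big].
\]
Differentiating in $x$ gives \eqref{slope}, and hence concavity.
\end{proof}

By Kolmogorov's criterion, $\zeta$ is tight on compact sets, uniformly in all parameters. The criterion also gives $\E\sup_{[A,A+T]}|\zeta|^4\le Ck^2T^2$. Summing over dyadic $T$ shows that
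\begin{equation}\label{glob}
\sup_{x\in[A,b]}\frac{|\zeta(x)|}{(1+x-A)^{2/3}}\quad\text{is tight.}
\end{equation}

For $x_0<x_1<x_2\le b$, the \emph{tent} $(x_0,x_1,x_2)$ is the piecewise affine function $h$ supported on $[x_0,x_2]$ with peak $h(x_1)=1$. For this function,
\[
\Delta=\frac{S_k(x_1)-S_k(x_0)}{x_1-x_0}-\frac{S_k(x_2)-S_k(x_1)}{x_2-x_1}.
\]

\begin{lemma}\label{contact}
Fix $k$ and a tent.
\begin{enumerate}
\item Suppose both sides of the tent have length at least one. Put
\[
Y=\min\Big\{\frac\Delta{2k},\ \min_{[x_0,x_2]}(F_k-F_{k+1})-1\Big\}.
\]
Once $t$ is large, $\P(Y\ge y)\le e^{1-y^2}$ for all $y>0$.
\item For all $\e,K>0$, we have $\P\big(|F_k(x_1)-F_{k+1}(x_1)|\le\e,\ |\Delta|\le K\big)\le2\e e^{K+k\sigma}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take $\Psi=1$ and $u=-y$ in \eqref{cm}. Since $\sigma\le2$, on the event $\{Y\ge y\}$ the exponent is at least $-\ka^2e^{-\ka}(x_2-x_0)+ky^2$. This is at least $y^2-1$ for large $t$.

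For (b), let $\Psi$ be the indicator of the event, and take $u\in[-1,0]$. The integral in \eqref{cm} is then nonpositive, and $\Delta(F^u)=\Delta(F)+ku\sigma$. So the probability is at most $e^{K+k\sigma}\P(|F_k(x_1)-F_{k+1}(x_1)+u|\le\e)$. Integrate over $u\in[-1,0]$.
\end{proof}

\begin{lemma}\label{conc}
Let $f_t$ be random continuous functions on an open interval $I$. Suppose that on each compact interval, $f_t$ is a concave function plus a tight sequence. Suppose also that for each compact interval $J\subset I$ and each $\e>0$, there are $K$ and a compact $J'\subset I$ with the following property. For large $t$, with probability at least $1-\e$, we have $\min_Jf_t\le K$, and $f_t\ge-K$ at some point of $J'$ on each side of $J$. Then $f_t$ is tight in $\cC(I)$.
\end{lemma}

\begin{proof}
Suppose a concave function is at least $-K$ at a point on each side of an interval, and at most $K$ at a point of its middle third. Then it lies between $-K$ and $5K$ on that interval. Bounded concave functions are uniformly Lipschitz on smaller intervals. The lemma follows.
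\end{proof}

\subsection{Tightness of the lower curves}

\begin{proposition}\label{tight}
Assume \eqref{hyp}. Let $r\in\{0,1\}$ and $G_i=F_{i+r}$. Suppose the following.
\begin{enumerate}[label=(\roman*),leftmargin=25pt]
\item $G_1$ is tight in $\cC(\Lambda^\circ)$, and each limit point $g$ satisfies $\P(g(x)\le-x^2/4)\to1$ as $|x|\to\infty$ in $\Lambda$.
\item If $r=1$, there are random affine functions $\ell$ such that $F_1-\ell$ is tight in $\cC(\Lambda)$, and each limit point $f$ satisfies $\P(f(x)\le x^2/8)\to1$ as $|x|\to\infty$ in $\Lambda$.
\item At the wall, $a':=(-1)^ra$ converges in $(-\infty,\infty]$, and if $r=1$ the slope of $\ell$ is $a'$.
\end{enumerate}
Then $G$ is tight in $\cC(\N\times\Lambda^\circ)$. At the wall it is tight in $\cC(\N\times\Lambda)$, provided that either $a'$ is bounded, or every limit point has finite limits $G_{2i-1}(0-)=G_{2i}(0-)$ for all $i$.
\end{proposition}

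\begin{proof}
\textbf{Step 1.} We reduce to a deterministic argument. Set $\ell=0$ if $r=0$, and put $T_k=G_1+\dots+G_k$ and $T_0=0$. For each negative integer $A$, Lemma \ref{dec} for $S_{k+r}$ gives $T_k=c_k+\zeta_k$ on $[A,b]$, with $c_k$ concave and $\zeta_k$ tight. When $r=1$, we have subtracted $\ell$ from the concave part and $F_1-\ell$ from the remainder. By \eqref{slope}, for rational $A\le x<y$ in $\Lambda$,
\begin{equation}\label{xi}
\ka^3\int_x^ye^{\ka(G_{k+1}-G_k)}=\Xi\cdot\big(c_k'(x)-c_k'(y)\big),\qquad\Xi\ge0,\quad\E\Xi=1.
\end{equation}

Consider the following countably many tight sequences: $G_1$, $r(F_1-\ell)$, all the $\zeta_k$, all the $\Xi$, and the positive parts of the variables $Y$ for tents with integer vertices. It suffices to prove tightness along a subsequence on which they converge jointly in law. By Skorokhod's theorem, we may assume that they converge almost surely.

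By (i), (ii), Lemma \ref{contact}(a) and the Borel--Cantelli lemma, there are deterministic integers $R_j\uparrow\infty$ with the following property. Almost surely, for each curve index and each integer $p$, the limits satisfy, for all large $j$,
\begin{equation}\label{bc}
G_1(-R_j)\le-R_j^2/4,\qquad r(F_1-\ell)(-R_j)\le R_j^2/8,\qquad Y\le\sqrt{R_j},
\end{equation}
where $Y$ belongs to the tent $(-R_j,p-1,p)$. In the bulk the mirror images hold as well. We fix such an outcome, and show that each $G_k$ is bounded and equicontinuous on compact sets.

\textbf{Step 2.} Call $k$ \emph{regular} on an open interval $I\subset\Lambda$ if $G_1,\dots,G_k$ are bounded on compact subsets of $I$, uniformly in large $t$. By (i), $k=1$ is regular on $\Lambda^\circ$.

If $k$ is regular on $I$, then $c_1,\dots,c_k$ have locally bounded slopes there. So $G_1,\dots,G_k$ are locally equicontinuous, and the integrals in \eqref{xi} tend to zero. It follows that $G_k\le\dots\le G_1$ on $I$, up to $o(1)$. It also follows that every subinterval of $I$ contains, for large $t$, a point where $G_{k+1}\le G_k$.

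Suppose $I\supset(-\infty,p]$, and consider the tent $(-R_j,p-1,p)$ for the index $k+r$. The quantity $\Delta$ is unchanged when we subtract $\ell$ from $S_{k+r}$. By \eqref{bc} and the ordering,
\[
(S_{k+r}-\ell)(-R_j)\le-R_j^2/8+o(1),
\]
while $S_{k+r}-\ell$ stays bounded at $p-1$ and $p$. So if $j$ is large, then $\Delta\ge R_j/9$ for all large $t$. Since $Y\le\sqrt{R_j}+o(1)$, the minimum defining $Y$ is its second term. Hence $G_{k+1}$ is bounded below at some point of $[-R_j,p]$.

We use this for $p$, and again for arbitrarily negative integers in place of $p$. The estimate in the proof of Lemma \ref{conc}, applied to $T_{k+1}$, shows that $k+1$ is regular on $(-\infty,-R_j)$. By induction, every $k$ is regular on some left half-line. In the bulk the mirrored tents supply points on the right as well, so every $k$ is regular on $\R$. This finishes the bulk case.

\textbf{Step 3.} At the wall, fix an even $k$, and choose $A$ so that $k$ is regular on $(-\infty,A+2)$. By \eqref{slope} and (iii), $c_j'(0)=-a'\ind_{j\text{ odd}}$. So for $j\le k$,
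\[
-a'\ind_{j\text{ odd}}\le c_j'\le C\quad\text{on }[A+1,0].
\]
Thus $T_j$ is bounded and equicontinuous on $[A+1,0]$ if $j$ is even, and for all $j$ if $a'$ is bounded.

Now let $j$ be odd and $a'\to\infty$. By \eqref{xi}, $\int_{A+1}^0e^{\ka(G_{j+1}-G_j)}\le C(1+a')$. Put $\e_t=(\ka+a')^{-2}$. By \eqref{hyp}, there is a point $y_t\in[-\e_t,0]$ where $G_{j+1}\le G_j+o(1)$. At that point
\[
2T_j=T_{j-1}+T_{j+1}+G_j-G_{j+1}\ge T_{j-1}+T_{j+1}-o(1).
\]
Between $y_t$ and $0$, the function $c_j$ drops by at most $a'\e_t=o(1)$. Therefore
\begin{equation}\label{end}
2T_j(0)\ge T_{j-1}(0)+T_{j+1}(0)-o(1).
\end{equation}
By concavity, $T_j$ is bounded on $[A+1,0]$ and equicontinuous on compact subsets of $[A+1,0)$. This proves tightness in $\cC(\N\times\Lambda^\circ)$.

For the last assertion, add $G$ to the list in Step 1, so that it converges almost surely on $(-\infty,0)$. The limit of $c_j$ extends continuously to $0$. Since $G_j(0-)=G_{j+1}(0-)$ in the limit, \eqref{end} says that $\liminf c_j(0)$ is at least the value of this extension at $0$. Concave functions with these two properties converge uniformly up to $0$.
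\end{proof}

\subsection{Properties of subsequential limits}

\begin{proposition}\label{gibbs}
Suppose that $G=(F_{i+r})_{i\in\N}$ is tight in $\cC(\N\times\Lambda^\circ)$, with $r\in\{0,1\}$. If $r=1$, suppose also that $F_1-\ell$ is tight for some affine functions $\ell$, and that $F_1\to\infty$ locally uniformly in probability. Then every limit point of $G$ has the Brownian Gibbs property on $\Lambda^\circ$.
\end{proposition}

\begin{proof}
The concave parts in \eqref{xi} are tight, so their slopes are tight on compact sets. Hence every limit point is weakly ordered. For each tent $\Delta$ is tight, so Lemma \ref{contact}(b) shows that the order is almost surely strict at each fixed point.

Now follow \cite{CH}. Realize the convergence almost surely, and resample finitely many consecutive curves on a compact interval. The boundary data converge, and the limiting endpoint data are strictly ordered. Almost surely, Brownian bridges do not touch each other or a given continuous curve without crossing. So the weight converges almost surely to the indicator of non-intersection, which has positive expectation. If $r=1$, the extra factor involving $F_1$ tends to one. By bounded convergence the resampling kernels converge, and the Gibbs property passes to the limit.
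\end{proof}

\section{The first two curves under KPZ scaling}\label{s4}

We assume \eqref{hyp} throughout. For an interval $J$, define the soft maximum
\[
\M_J[f]=\ka^{-1}\log\Big(\ka^2\int_Je^{\ka f(y)}dy\Big).
\]
If $f_t\to f$ uniformly on a compact $J$, with $f$ continuous, then $\M_J[f_t]\to\max_Jf$. If $v_t\ge0$ and $\log(1+v_t)=o(\ka)$, then $\M_J[-v_t|y-x|]\to0$ for $x\in J$.

Let $D$ be obtained from $\log\cZ_\infty$ by the scaling \eqref{scale}. Its law does not depend on $\alpha$. Identities \eqref{down} and \eqref{up} become
\begin{align}
D(x)-F_1(x)&=\M_{[x,b]}[F_2-F_1],\label{sdown}\\
F_1(x)&\eqd\M_{(-\infty,x]}\big[D(y)+B(x)-B(y)-(a+b)(x-y)\big].\label{sup}
\end{align}
The first holds almost surely, and the second in law as processes.

We need some full-space facts. Put
\[
\mathfrak h_t(y)=\ka^{-1}\Big(\log\cZ(y\ka^2,0;0,t)+\frac t{24}\Big),\qquad
\mathfrak s_t(x,y)=\ka^{-1}\Big(\log\cZ(x\ka^2,0;y\ka^2,t/2)+\frac t{48}\Big).
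\]
By \cite{Wu}, $\mathfrak h_t\Rightarrow\fA_1$ and $\mathfrak s_t\Rightarrow\mathfrak S$ locally uniformly. By \cite[Proposition 4.2]{CGH}, the variables $\sup_y(\mathfrak h_t(y)+y^2/4)$ and, for fixed $x$, $\sup_y(\mathfrak s_t(x,y)+(x-y)^2/2)$ are tight.

Finally, \cite[Proposition 1.3]{DS}, a continuum version of an identity in \cite{BW}, states that for each fixed $x\le0$,
\[
\int_{-\infty}^x\cZ_\alpha(y,t)\,dy\eqd2\int_0^\infty e^{B(y)-\alpha y}\cZ(y,0;x,t)\,dy.
\]
Let $U(x)=\M_{(-\infty,x]}[F_1(y)-b(x-y)]$. By the shear invariance of $\cZ$, the identity reads
\begin{equation}\label{bw}
U(x)+\frac{x^2}2\eqd X_t(a+b-x),\qquad X_t(v):=\ka^{-1}\log2+\M_{[0,\infty)}[\mathfrak h_t(y)+B(y)-vy].
\end{equation}
The function $X_t$ is decreasing. By the facts above, $X_t(0)$ is tight, and $X_t(v_t)\Rightarrow\fA_1(0)$ whenever $v_t\to\infty$ with $\log v_t=o(\ka)$.

\subsection{The Dirichlet curve}

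\begin{proposition}\label{dir}
\begin{enumerate}
\item At the wall, $D\Rightarrow\fL_1^\infty$ in $\cC((-\infty,0))$.
\item In the bulk, $D\Rightarrow\fA_1$ in $\cC(\R)$, and $\sup_{0\le x<b}(D(x)+x)$ is tight.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) We may take $\alpha=0$. By Proposition \ref{iden}(c),
\[
F_1(x)\eqd\ka^{-1}\log2+\M_\R[\mathfrak s_t(0,\cdot)+\mathfrak s_t(x,\cdot)].
\]
By the facts about $\mathfrak s_t$ and Proposition \ref{zero}(a), the finite-dimensional distributions of $F_1$ converge to those of $\fL_1^0$. By \cite[Theorem 1.4]{DS}, $F$ is tight in $\cC(\N\times(-\infty,0])$. So Proposition \ref{gibbs} and \cite{DM} give $F\Rightarrow\fL^0$. The claim now follows from \eqref{sdown} and Proposition \ref{zero}(b).

(b) We may take $\alpha=1$. We first show that $F\Rightarrow\fA$, beginning as in \cite[Lemma 9.5]{DS}. By \eqref{bw}, $U(x)+x^2/2\Rightarrow\fA_1(0)$ for each $x$. For $J=[x-\e,x]$,
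\[
e^{\ka U(x)}=e^{\ka\M_J[F_1(y)-b(x-y)]}+e^{\ka(U(x-\e)-b\e)}.
\]
The last term is negligible because $b\to\infty$. Hence
\[
\min_JF_1-o_\P(1)\le U(x)\le\max_JF_1+o_\P(1).
\]
By Lemmas \ref{dec} and \ref{conc}, $F_1$ is tight. Letting $\e\downarrow0$ then gives $F_1(x)+x^2/2\Rightarrow\fA_1(0)$.

By Propositions \ref{tight} and \ref{gibbs} with $r=0$, $F$ is tight and its limit points are Brownian Gibbs. By \cite[Corollary 2.11]{AH}, a Brownian Gibbs line ensemble on $\R$ whose top curve plus $x^2/2$ is tight in $x$ has the law of $\fA$ plus an independent affine function. Here the one-point laws are those of $\fA_1$, so comparing characteristic functions shows that the affine function is zero. Thus $F\Rightarrow\fA$.

Next we show that $D-F_1\to0$ locally uniformly in probability. By \eqref{sdown}, this difference is decreasing in $x$. For $A<x$, \eqref{slope} gives
\[
\E\big[\ka e^{\ka(D-F_1)(x)}\,\big|\,\cG_{1,A}\big]=c'(x)+a+b,
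\]
and $c'(x)$ is tight. By \eqref{hyp} and Markov's inequality, $(D-F_1)(x)\le o_\P(1)$. In the other direction, for $x\le b-1$,
\[
(D-F_1)(x)\ge\M_{[-1,0]}[\fH_2^{t,1;0}-\fH_1^{t,1;0}]\ge-o_\P(1).
\]
The last step holds because $\fH^{t,1;0}$ is tight, and the first two curves of each limit point meet at $0$ \cite[Theorems 1.4 and 1.5(c)]{DS}. So $D\Rightarrow\fA_1$.

For the last claim, write $F_1=c+\zeta$ on $[0,b]$, by Lemma \ref{dec} with $A=0$. Given $\e>0$, choose $M$ so that $(c(M)-c(0))/M\le-2$ with probability at least $1-\e$ for large $t$. This is possible by \eqref{glob} and the parabolic decay of $\fA_1$. By concavity, $c(x)\le c(0)-2x$ on $[M,b]$ on this event. Using \eqref{glob} again, $\sup_{[0,b]}(F_1(x)+x)$ is tight. Finally, $D(x)\le F_1(x)+(D-F_1)(0)$ for $x\ge0$.
\end{proof}

\subsection{The top curve}

\begin{proposition}\label{top}
Let $\nu>-\infty$. In $\cC(\Lambda^\circ)$, the curve $F_1$ converges weakly to $\Rf_\nu\fL_1^\infty$ at the wall, and to $\Rf_\nu\fA_1$ in the bulk. The limit plus $x^2/2$ is tight from above as $x\to-\infty$.
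\end{proposition}

\begin{proof}
Realize $F_1$ as the right side of \eqref{sup}. Fix $M>\max\{-\nu,0\}$. Let $y_M$ minimize $F_1$ on the interval of length $1/(\ka+\ka b)$ with right endpoint $-M$. The definition of $U$ and \eqref{hyp} give $F_1(y_M)\le U(-M)+o(1)$. By \eqref{bw}, for large $t$,
\begin{equation}\label{tail}
F_1(y_M)+M^2/2\quad\text{is stochastically at most}\quad X_t(0)+o(1).
\end{equation}

For $x>-M$, split the integral in \eqref{sup} at $y_M$. The part over $(-\infty,y_M]$ has soft maximum exactly
\[
F_1(y_M)+B(x)-B(y_M)-(a+b)(x-y_M).
\]
By \eqref{tail}, this tends to $-\infty$ in probability as $t\to\infty$ and then $M\to\infty$, locally uniformly in $x$. Let $g$ be the limit of $D$ from Proposition \ref{dir}. The part over $[y_M,x]$ converges locally uniformly to $\max_{-M\le y\le x}\{g(y)+B(x)-B(y)-\nu(x-y)\}$ if $\nu$ is finite, and to $g(x)$ if $\nu=\infty$. Letting $M\to\infty$ proves the convergence. The last claim follows from \eqref{tail}.
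\end{proof}

\begin{proposition}\label{sep}
Let $\nu=-\infty$ and $d=-(a+b)$.
\begin{enumerate}
\item $\Gamma_t$ can be coupled to a Brownian motion as stated in Theorem \ref{main}(c).
\item Let $\ell(x)=F_1(0)+dx$. Then $F_1-\ell$ converges in $\cC(\Lambda)$ to a Brownian motion, and $F_1\to\infty$ locally uniformly in probability.
\end{enumerate}
\end{proposition}

\begin{proof}
For large $t$ we have $\alpha<0$ and $d\le|a|$. Let $F^*=\fH^{t,\alpha;|\alpha|}$, which is centered at the transition point. By \eqref{scale},
\begin{equation}\label{star}
\Gamma_t(x\ka^2)=\ka F_1^*(x),\qquad F_1(x)=F_1^*(x+d)+dx+d^2/2.
\end{equation}
The ensemble $F^*$ is in the bulk, and its drift in \eqref{sup} is zero. So we may write $F_1^*=B+\rho$, where $B(0)=0$ and $\rho(x)=\M_{(-\infty,x]}[D-B]$ is increasing. By Proposition \ref{top}, $\rho(0)=F_1^*(0)$ is tight. By Proposition \ref{dir}(b), $D(y)-B(y)\le K-y/2$ on $[0,|a|)$, with $K$ tight. Hence for $0\le x\le|a|$,
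\[
e^{\ka\rho(|a|)}\le e^{\ka\rho(x)}+2\ka e^{\ka(K-x/2)}.
\]
Taking $x=0$ shows that $\sup_{[0,|a|]}|\rho|$ is tight, which is (a). Taking $x=d/2$ shows that $\rho(|a|)-\rho(d/2)=o_\P(1)$. By \eqref{star}, it follows that
\[
(F_1-\ell)(x)=B(x+d)-B(d)+o_\P(1)
\]
locally uniformly on $\Lambda$. Also $F_1(0)=d^2/2+B(d)+\rho(d)$, and $d\to\infty$. This proves (b).
\end{proof}

\subsection{The second curve}
Here $D$ is coupled to $F$ by \eqref{sdown}.

\begin{proposition}\label{second}
\begin{enumerate}
\item If $\nu=-\infty$, then $F_2-D\to0$ in probability in $\cC(\Lambda^\circ)$.
\item In the bulk, if $\nu\in\R$, then $F_2$ is tight in $\cC(\R)$, and each limit point is stochastically dominated by $\fA_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $f=F_1-\ell$ be as in Proposition \ref{sep}, and let $J=[x,x+\e]\subset\Lambda^\circ$. The functions $D$ and $f$ are tight, and the slope $d$ of $\ell$ tends to infinity. So $(D-F_1)(x+\e)-(D-F_1)(x)\to-\infty$ in probability. By \eqref{sdown}, $\M_J[F_2-F_1]=(D-F_1)(x)+o_\P(1)$, which means that
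\[
\M_J\big[F_2(y)-d(y-x)-f(y)+f(x)\big]=D(x)+o_\P(1).
\]
Since $\log d=o(\ka)$, we obtain
\[
\min_JF_2-\operatorname{osc}_Jf-o_\P(1)\le D(x)\le\max_JF_2+\operatorname{osc}_Jf+o_\P(1),
\]
where $\operatorname{osc}_Jf=\max_Jf-\min_Jf$. By Lemma \ref{dec}, $F_2=(S_2-\ell)-f$ is a concave function plus a tight sequence. So Lemma \ref{conc} shows that $F_2$ is tight. Letting $\e\downarrow0$ gives (a).

(b) Now $F_1$ and $D$ are tight, and $F_2=S_2-F_1$ is a concave function plus a tight sequence. We check the three pointwise bounds in Lemma \ref{conc}. First, \eqref{sdown} gives
\begin{equation}\label{low}
\min_{[x,x+\e]}(F_2-F_1)\le(D-F_1)(x)+o(1).
\end{equation}

Second, we find points on the right. We have $\Rf_\nu\fA_1(R)\ge\fA_1(0)+B(R)-B(0)-\nu R$ for $R>0$, while $\fA_1(R)+R^2/2$ is tight. So $(D-F_1)(R)\to-\infty$ in probability as $t\to\infty$ and then $R\to\infty$. For large $R$, with probability close to one, the interval $[x,R]$ therefore carries at least half of the integral in \eqref{sdown}. On this event $\max_{[x,R]}(F_2-F_1)\ge(D-F_1)(x)-o(1)$.

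Third, we find points on the left, using Lemma \ref{contact}(a) with $k=1$ and the tent $(-R,x-1,x)$. By the decay in Proposition \ref{top}, $\Delta\to\infty$ in probability as $t\to\infty$ and then $R\to\infty$. So for large $y$, and then large $R$, we have $\max_{[-R,x]}(F_2-F_1)\ge-y-1$ with probability close to one.

Thus $F_2$ is tight. By \eqref{low}, $F_2\le D$ in every joint limit.
\end{proof}

\section{Convergence of the HSKPZ line ensemble}\label{s5}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Part (a).} By Propositions \ref{top} and \ref{zero}(c), $F_1\Rightarrow\fL_1^\nu$ on $(-\infty,0)$. Propositions \ref{tight} and \ref{gibbs} apply with $r=0$. By \cite{DM}, $F\Rightarrow\fL^\nu$ on $(-\infty,0)$. The last assertion of Proposition \ref{tight} extends the convergence to the wall; when $\nu=\infty$, its hypothesis holds by \eqref{pin}.

\textbf{Part (b).} For $\nu=\infty$ the argument is the same, with $F_1\Rightarrow\fA_1$.

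For $\nu\in\R$, apply Proposition \ref{tight} with $r=1$ and $\ell=0$. Hypothesis (i) holds by Proposition \ref{second}(b). Hypothesis (ii) holds by Proposition \ref{top} and the bound
\[
\Rf_\nu\fA_1(x)\le B(x)-\nu x+\sup_{y\in\R}\{\fA_1(y)-B(y)+\nu y\},
\]
in which the supremum is almost surely finite. So $F$ is tight. By Proposition \ref{gibbs} with $r=0$, each limit point is Brownian Gibbs, and its top curve has the law of $\Rf_\nu\fA_1$. Hence $\fW^\nu$ exists, and by \cite{DM} it is the only limit point.

\textbf{Part (c).} By Propositions \ref{second}(a) and \ref{dir}, $F_2$ converges on $\Lambda^\circ$ to $\fL_1^\infty$ at the wall, and to $\fA_1$ in the bulk. Proposition \ref{sep}(b) verifies the remaining hypotheses of Propositions \ref{tight} and \ref{gibbs} with $r=1$. As in part (a), $(F_{i+1})_{i\in\N}$ converges in $\cC(\N\times\Lambda)$ to $\fL^\infty$ or $\fA$.

The coupling is Proposition \ref{sep}(a). Since $\tau^{1/2}=d^{1/2}\ka$ and $d\to\infty$, it shows that
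\[
V_t(u)=\tau^{-1/2}\big(\Gamma_t(u\tau)-\Gamma_t(0)\big),\qquad u\in[0,1],
\]
converges to a standard Brownian motion $B$, and that $\tau^{-1/2}\Gamma_t(0)=o_\P(1)$.

It remains to prove independence. Let $\cG$ be the $\sigma$-algebra $\cG_{1,0}$ of the ensemble $F^*$. It contains all the lower curves. Given $\cG$, the curve $F_1^*$ on $[0,|a|]$ is a driftless Brownian motion above a soft floor. Removing the floor lowers it stochastically \cite[Lemma 4.13]{DS}. So $\E[\phi(V_t)\mid\cG]\ge\E\phi(B)$ for every bounded, continuous, increasing functional $\phi$. As $\E\phi(V_t)\to\E\phi(B)$, it follows that $\E[\phi(V_t)\mid\cG]\to\E\phi(B)$ in $L^1$. Such functionals determine laws on $\cC([0,1])$. Hence every joint limit of $V_t$ and the lower curves is a product measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tv}]
In both parts we compare $G$ with a second ensemble $\tilde G$ that has the same weak limit. In (a), $\tilde G$ is the limit itself, and $J'\subset\Lambda^\circ$ is a compact interval with $J$ in its interior. In (b), we take $\tilde G=\fH^{t,-\alpha;0}$, $J=[-M,0]$ and $J'=[-M-1,0]$, and we may assume that $k$ is even. By Theorem \ref{main}, we can couple the ensembles so that $G-\tilde G\to0$ in probability.

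Let $Q$ and $\tilde Q$ be the conditional laws of the first $k$ curves of $G$ and $\tilde G$ on $J'$, given by their Gibbs properties. These are two-sided in (a) and one-sided in (b). In (b), both laws have drifts $(-1)^i|a|$. We write these drifts as the weight $\exp(\sum_i(-1)^i|a|f_i(0))$ on driftless Brownian motions $f_1,\dots,f_k$.

Let $h:J'\to\R^k$ be the continuous function that vanishes on $J$, is affine on each component of $J'\setminus J$, and translates the endpoint data of $Q$ to those of $\tilde Q$. Then $h\to0$ in probability.

For $\delta>0$, let $\mathsf E_\delta$ be the set of $f$ that satisfy three conditions:
\begin{itemize}[leftmargin=20pt]
\item $\|f\|_\infty\le1/\delta$;
\item $f_k\ge G_{k+1}+\delta$ on $J'$;
\item $f_i\ge f_{i+1}+\delta$ for $i<k$, on $J'$ in case (a) and on $J'\setminus J$ in case (b).
\end{itemize}
The limiting ensemble satisfies these conditions with probability tending to one as $\delta\downarrow0$; in (b) this uses \eqref{pin} and that $k$ is even. So for small $\delta$ and large $t$, both $Q(\mathsf E_\delta)$ and $\tilde Q(\mathsf E_\delta+h)$ are close to one with high probability.

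We compare $Q$ with $\tilde Q(\,\cdot+h)$ on $\mathsf E_\delta$. The Cameron--Martin factor for $h$ tends to one uniformly. So do the weights involving the floor, those involving $F_1$ when $\nu=-\infty$, and those between curves where they are $\delta$-separated. The remaining factors occur only in (b). They depend only on $f|_J$, and they are the same for the two measures. Thus on $\mathsf E_\delta$ the two measures are proportional, up to a uniform factor $1+o_\P(1)$. Since both give $\mathsf E_\delta$ mass close to one, their total variation distance tends to zero in probability. As $h$ vanishes on $J$, restricting to $J$ and averaging over the boundary data proves the theorem.
\end{proof}

\end{document}
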